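\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\g}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inter}{int}

\title{Explosions without saddle-nodes or tangencies\\ in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An {\it explosion} is the sudden appearance of chain recurrent points in a region that had none. A conjecture going back to Newhouse and Palis asserts that in generic one-parameter families of planar diffeomorphisms, every explosion comes from a saddle-node or from a tangency between invariant manifolds of periodic orbits. Sander and Yorke established the analogue for interval maps. We show that the planar statement is false. On every closed surface there is an open set of smooth families whose generic member explodes at a Kupka--Smale diffeomorphism.
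\end{abstract}

\section{Introduction}

As a parameter varies, recurrence can appear all at once in an open region of phase space. Such an event is an {\bf explosion}. The familiar planar examples, among them the crises of the H\'enon map, are governed by periodic orbits: a saddle-node occurs, or a stable and an unstable manifold become tangent. Explosions at heteroclinic tangencies were classified by Alligood, Sander and Yorke~\cite{ASY}. The conjecture that generic planar families have no other explosions is formulated by Sander and Yorke~\cite{SY}, who attribute it to Newhouse and Palis~\cite{NP}. They prove its one-dimensional version as a step towards the planar one.

Newhouse, Palis and Takens~\cite{NPT} obtained the periodic alternative at the first bifurcation of a Morse--Smale system, assuming that the limit set stays finite. In the other direction, Horita, Muniz and Sabini~\cite{HMS1,HMS2} found Kupka--Smale maps on the boundary of hyperbolicity, on the circle and on surfaces. Those results hold with positive probability, which does not contradict a statement about generic families. We disprove the conjecture on explosions in the generic sense in which it is posed.

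Let $M$ be a closed surface. Families are indexed by $\lambda\in[-1,1]$ and carry the $C^s$ topology. There is an absolute integer $r$ such that the following hold for all $r\le s\le\infty$.

\begin{theorem}[Explosions at an aperiodic set]\label{T:one}
There are a nonempty open set $\mathcal O$ of $C^s$ families of diffeomorphisms of $M$, isotopic to the identity, and a closed disc $\Delta\subset M$, such that every family in $\mathcal O$ has a parameter $\lambda_0\in(-1,1)$ with these properties.
\begin{enumerate}
\item For every $\lambda<\lambda_0$, no point of $\Delta$ is chain recurrent.
\item At $\lambda_0$, some interior point of $\Delta$ is chain recurrent.
\item At $\lambda_0$, all orbits starting in $\Delta$ converge to a compact set containing no periodic point.
\end{enumerate}
\end{theorem}

\begin{theorem}[Failure of the planar classification]\label{T:two}
For a residual set of families in $\mathcal O$, all periodic orbits of $f_{\lambda_0}$ are hyperbolic and all their stable and unstable manifolds meet transversally. Thus the explosion involves neither a saddle-node nor a tangency of periodic orbits.
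\end{theorem}

The construction takes place in a disc, so it applies to the plane as well. Our maps are not area contracting, and $\lambda_0$ is not their first bifurcation. We do not decide the form of the conjecture that concerns the first bifurcation of a Morse--Smale diffeomorphism.

The disc $\Delta$ is a wandering domain attracted to an infinitely renormalizable set. Wandering domains on surfaces were constructed in \cite{CV,KS}, by infinitely many perturbations, and in \cite{BB}, using five parameters. Here only one parameter is available, so we build a renormalization that removes every perturbation except one. The map contains a computer, which steers a small disc along an itinerary whose return map is a copy of the map itself. The itinerary is arranged so that the effects of a perturbation cancel to first order.

Several ideas are borrowed. Stability through self-simulation is due to G\'acs~\cite{G}, and the affine model of a Turing machine to Moore~\cite{Mo}. Cancelling systematic errors by repetition and by Lie brackets is familiar in quantum control~\cite{VK,LK}. Prescribed maps are produced as renormalizations in \cite{T,BGH}.

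Section~\ref{S:def} fixes notation. Section~\ref{S:machine} builds the computer, Section~\ref{S:cancel} makes its errors controllable, and Section~\ref{S:program} programs it. Section~\ref{S:renorm} constructs the renormalization. The two theorems are proved in Section~\ref{S:main}.

\section{Basic definitions}\label{S:def}

\begin{definition}[Chain explosions, after \cite{SY}]
A point is {\bf chain recurrent} if it lies on a closed $\epsilon$-pseudo-orbit for every $\epsilon>0$. A pair $(x,\lambda_0)$ is an {\bf explosion point} if $x$ is chain recurrent for $f_{\lambda_0}$, while a fixed neighborhood of $x$ is free of chain recurrent points for all $\lambda$ on one side of $\lambda_0$.
\end{definition}

We use three standard facts~\cite{C}. The chain recurrent set is upper semicontinuous in $f$. It is the same for $f$ and $f^n$. If $Z$ is compact and $f(Z)\subset\inter Z$, its chain recurrent points lie in $\bigcap_{n\ge0}f^n(Z)$.

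\paragraph{Scales.} Let $N=2^{m!}$. For each fixed rational $c>0$, the number $N^c$ is a power of $4$ once $m$ is large. Put
\[
\sigma=N^{-1},\quad \e=N^{-1/10},\quad A=N^a,\quad B=A^{-100},\quad \eta=N^{-k},\quad \tau=A^{110}\eta,
\]
and $r=2000a$, so that $\e^r=A^{-200}$. The choices are made in this order: the absolute integer $a\ge10$; the finite constructions of Sections~\ref{S:machine} and~\ref{S:cancel}; a large integer $k$; the program; and finally a large $m$. Constants in $O(\cdot)$ do not depend on $m$. In a bound $N^C$, the exponent depends on none of the last three choices.

\paragraph{Errors.} Write $g^*e=Dg^{-1}\cdot e\circ g$ for the pullback of a vector field. If an intended, or {\bf nominal}, map $g$ is replaced by $g\circ(\id+e)$, we call $e$ its {\bf error}. Words are executed from left to right. If $g_i$ has error $e_i$ and $G_i=g_i\circ\dots\circ g_1$, the error of the word $g_1\cdots g_n$ is defined to be $\sum G_{i-1}^*e_i$. The next lemma justifies this first order calculus.

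\begin{lemma}\label{L:add}
Suppose that $n$, and the $C^{r+2}$ norms of the $G_i$ near a compact set and of their inverses, are at most $N^C$. Let $e_i=\pi_i+R_i$ with $\|\pi_i\|_{C^{r+1}},\|R_i\|_{C^r}\le N^C\eta$. For large $k$ the perturbed composition is $G_n\circ(\id+e)$, where, in the $C^r$ norm,
\[
e=\sum G_{i-1}^*\pi_i+O\Big(\sum\|G_{i-1}^*R_i\|_{C^r}\Big)+O(N^{C'}\eta^2),
\]
and $C'$ depends only on $C$ and $r$.
\end{lemma}

\begin{proof}
The map $\id+e$ is the composition of the maps $G_{i-1}^{-1}\circ(\id+e_i)\circ G_{i-1}=\id+G_{i-1}^*e_i+O(N^{C'}\eta^2)$. For small $Y$ we have $\|X\circ(\id+Y)-X\|_{C^r}=O(\|X\|_{C^{r+1}}\|Y\|_{C^r})$ and $\|X\circ(\id+Y)\|_{C^r}\le2\|X\|_{C^r}$. Use the first estimate on the $\pi_i$ and the second on the other terms.
\end{proof}

Let $\g$ be the Lie algebra of polynomial vector fields in $(u,v)$ with rational coefficients, and let $J$ be rotation by a right angle. The following facts are classical.

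\begin{lemma}\label{L:lie}
The fields $u\partial_v$, $u^2\partial_u$, $u^2\partial_v$ and their rotations by $J$ generate an algebra containing all fields that vanish to second order. The fields $\partial_u,u^2\partial_u,u^2\partial_v$ and their rotations generate $\g$. The algebra $\g$ is simple, its module endomorphisms are scalars, and its derivations are inner.
\end{lemma}

\begin{proof}
The fields of degree $d\ge2$ form an $\mathfrak{sl}_2$-module with two distinct irreducible summands. It is generated by any nonzero divergence free field together with any field of nonzero divergence. Such pairs are $u^2\partial_v,u^2\partial_u$ and $[v^2\partial_u,u^d\partial_v],[v^2\partial_u,u^d\partial_u]$. This gives the generation statements.

A nonzero ideal contains a constant field, by differentiation, and hence everything. A module endomorphism is scalar on the constants, so it is scalar by simplicity. Given a derivation, subtract inner ones so that it kills $\partial_u,\partial_v$ (by the Poincar\'e lemma) and then the Euler field. It now preserves degree and commutes with differentiation, so it vanishes by induction on degree.
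\end{proof}

\section{The machine}\label{S:machine}

The machine consists of finitely many copies of the $(x,y)$ plane, called {\bf rooms}, and finitely many {\bf branches}. A branch maps a solid ellipse in a room into a room. The domains are pairwise disjoint, and the images lie in pairwise disjoint solid ellipses. These ellipses are rational and independent of $N$.

A branch is either $(x,y+qx^2)$, or $(x/(1-qx),y)$, or a composition of translations, linear shears and diagonal maps whose entries are rational squares. Coefficients are fixed rationals, except that translations and shears may involve terms $q2^{-i}\to0$ with $i=O(\log N)$.

\paragraph{Stretchers.} Let $(\mu_1,\mu_2)$ be $(4,\frac14)$, $(16,\frac14)$ or $(4,\frac1{16})$. Take a new room with the branch $(\mu_1x,\mu_2y)$ on the ellipse with semiaxes $\frac12,\frac32$. Enter it by translating the disc of radius $\frac15$ about the origin by $(\mu_1^{-j},1)$. Leave it by translating the disc of radius $\frac15$ about $(1,0)$ by $(-1,-\mu_2^j)$. A point with $|\mu_1^jx|,|y|\le\frac1{10}$ leaves after $j$ turns as $(\mu_1^jx,\mu_2^jy)$. We call this a {\bf stretcher}, and also use it with $x$ and $y$ exchanged.

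\paragraph{Turing machines.} Following \cite{Mo}, give a one-tape machine a room for each state. Its symbols are nonnegative integers, with $0$ the blank. With $Q$ a large power of $4$, encode the tape $(d_i)$, indexed from the head, by
\[
x=\sum_{i\ge0}d_{-1-i}Q^{-i},\qquad y=\sum_{i\ge0}d_iQ^{-i}.
\]
Rewriting is a vertical translation. A right move is $(d+x/Q,Q(y-d))$ and a left move is its inverse. Each is defined on a thin ellipse around the configurations whose relevant digit is $d$. For a reversible machine in Bennett's form, the domains are disjoint and so are the images. A point slightly displaced from a configuration follows the same computation, and each move multiplies its displacement by $\operatorname{diag}(Q^{\mp1},Q^{\pm1})$.

We need one result from complexity theory \cite{Be,LMT}: {\it a length preserving bijection of strings which, together with its inverse, is computable in linear space is computed in place by a reversible one-tape machine using linear space.} The head can be taken to start and end on the first cell.

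\paragraph{Programs.} The machine will act on a variable $z=(u,v)$. The {\bf letters} are $I=\id$, the maps
\begin{gather*}
J,\quad D=(4u,v),\quad V=(u,v+u),\quad G=(u,v+u^2),\quad \Phi=\Big(\frac u{1-u},v\Big),\\
h=(\e u,v),\quad W=(u,v+\e u),\quad U=(u+\e,v),\quad T=(u+\sigma^2,v),
\end{gather*}
and their inverses. The letter inverse to $\ell$ is $\bar\ell$, with $\bar I=I$.

A {\bf program} is an algorithm that receives $m$ and its own code, and prints a word $\omega$ of between $N$ and $N^2$ letters using at most $3\log_2N$ bits of memory. Number the letters cyclically, giving number $0$ to the $N$th letter from the end. Replace letter number $i$, say $\ell$, by $\ell\bar\ell\ell\bar\ell\ell$. The positions $(i,j)$, $1\le j\le5$, of the resulting cyclic word are {\bf sites}. The letter at a site is its {\bf color}.

The tape of a site holds its color in cell $0$. Then come the code, $m$, $j$, the number $i$ written with $2\log_2N$ ternary digits, padding, and an end marker in cell $C_0\log_2N$. Here $C_0$ is an absolute constant leaving room to simulate the program. For $j=1,\dots,5$, each digit $d$ of $i$ is stored as
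\[
d,\quad d,\quad d+1\bmod 3,\quad 2-d,\quad d+2\bmod 3
\]
respectively. The {\bf address} of the site is $p=\sum_{n\ge1}d_nQ^{-n}<\frac1{20}$. By construction,
\begin{equation}\label{E:sums}
p_{i,1}+p_{i,3}+p_{i,5}\quad\text{and}\quad p_{i,2}+p_{i,4}\quad\text{do not depend on } i.
\end{equation}

Send the tape of each site, for any program that runs in the space provided, to the tape of the next site, and fix all other strings. This is one bijection, independent of the program, to which the quoted result applies. Fix reversible machines for it and for its inverse. They use $n=O(\log N)$ cells, with an absolute constant. We choose $a$ so that $Q^n$ and the running times are at most $A^{1/2}$.

\paragraph{Commands.} There are four {\bf commands}: $\mathsf n$ and $\bar{\mathsf n}$ go to the next and previous site, while $\mathsf s$ and $\bar{\mathsf s}$ apply $(u\pm v,v)$. For each command and color there are two rooms, an outgoing and an incoming {\bf port}. A point in a port is written
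\begin{equation}\label{E:port}
(x,y)=\big(b+u/A,\ B(p+v/A)\big),
\end{equation}
where $p$ is the current address and the {\bf label} $b$ is a rational with $|b|<\frac1{20}$.

From an outgoing port, apply the stretcher $\operatorname{diag}(B,B^{-1})$ and add the color digit to $y$. Run the Turing machine. Subtract the new color digit, sending each color to its own room. Finally apply $\operatorname{diag}(B^{-1},B)$, arriving in an incoming port. This performs $\mathsf n$ or $\bar{\mathsf n}$ and preserves $b,u,v$. For $\mathsf s$ and $\bar{\mathsf s}$, use a machine that walks to the end marker $d$, in cell $n$ say, and back. At the marker insert the shear $x\mapsto x\pm Q^{-2n}B(y-d)$.

\paragraph{Gates.} A {\bf move} is a rational translation of $z$, or one of
\[
(q^2u,v),\quad (u,v+qu),\quad (u,v+qu^2),\quad (u/(1-qu),v),\qquad q\in\Q\setminus\{0\}.
\]
Moves of the last type are called M\"obius moves. All moves, and all letters except $J,\bar J$, commute with vertical translations, so they can be performed without knowing $p$. A {\bf gate} is a chain of branches that starts near $(b,0)$ in an incoming port, subtracts $b$, performs a fixed sequence of these maps, and adds a new label in an outgoing port of the same color.

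In the coordinates \eqref{E:port}, each polynomial map in question other than $h,\bar h$ is a single branch. Two stretchers, the first of which expands $y$ by $4^j\le A$, multiply $x$ by $4^{\pm j}$ and restore $y$. This gives $h$ and $\bar h$. For a M\"obius move, enlarge $x$ in this way until $x=u$, apply the M\"obius branch, and shrink $x$ again. Constant rescalings keep the points in the range of the stretchers.

\paragraph{Perturbations.} Now give every branch an error of $C^r$ norm $O(\eta)$. Cut the two stretchers of each command at their halfway times. The part between the cuts is a {\bf counter phase}. The part between two successive counter phases is a {\bf gate phase}. Put $|R|_\e=\max_{j\le r}\e^j\sup|D^jR|$.

\begin{lemma}[Two kinds of error]\label{L:phases}
Let $z$ range within $O(\e)$ of a fixed point, with $u=O(\e)$ at M\"obius moves. In the variable $z$:
\begin{enumerate}
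\item a counter phase has error $e+be'+R$, where $e,e'$ depend on the site and the command but not on the label;
\item a gate phase has error $e+pe'+R$, where $e,e'$ depend on the gate but not on the site.
\end{enumerate}
The fields $e,e'$ are polynomial of degree less than $r$, with coefficients $O(A^{103}\eta)$, and $|R|_\e=O(A^{-48}\eta)$.
\end{lemma}

\begin{proof}
At each of the $O(\log N)$ steps of a gate phase, the point has the form
\[
\xi+\big(\alpha g_1(u),\ \beta(Ap+v+g_2(u))\big).
\]
Here $\xi,\alpha,\beta,g_1,g_2$ do not depend on the site, $g_1=O(\e)$, and $g_1,g_2,1/g_1'$ are bounded with all derivatives. Up to constants, $\alpha\le1$ and $B/A\le\beta\le\min(\alpha,\sqrt B/A)$.

Expand the error of the branch at $\xi$ to order $r-1$. Pulling back to $z$ costs a factor $O(1/\beta)$. The Taylor remainder contributes $O(\e^r\eta/\beta)$. The terms at least quadratic in the vertical displacement contribute $O(A^2\beta\eta)=O(A^{-49}\eta)$. The other terms are affine in $p$ and of size $O(\eta/\beta)$. Replacing them by their Taylor polynomials in $z$ again costs $O(\e^r\eta/\beta)$.

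In a counter phase the point is $\xi+(\alpha(Ab+\tilde u),\beta v)$, where $\tilde u$ is $u$ or $u\pm v$, and $\xi,\alpha,\beta$ do not depend on $b$. Now $BA^{-3/2}\le\alpha\le\min(\beta,\sqrt B/A)$ and $\beta\le A^{-1/2}$. The same argument applies with the coordinates exchanged, and there are $O(A^{1/2})$ steps.
\end{proof}

\section{Cancellation of errors}\label{S:cancel}

The polynomial errors in Lemma~\ref{L:phases} may be far larger than $\eta$. We first remove those that vary with the site, and then learn to undo the others. Both steps use one lemma. Let $\cJ$ be the space of rational vector field jets at the origin, of some fixed order.

\begin{lemma}[Cones of errors]\label{L:cone}
Let $\mathcal V$ be a finite dimensional rational vector space, let $E\subset\cJ\otimes\mathcal V$ be closed under addition, and let $\mathcal C$ be the closed real convex cone spanned by $E$.
\begin{enumerate}
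\item If $\mathcal C$ is the whole space, then $E$ is a group and contains a positive multiple of every rational vector.
\item Suppose $\mathcal C$ is invariant under pullback by $J,D,V,G,\Phi$ and their inverses. If some element of $\mathcal C$ has constant term $\partial_u\otimes\zeta_1+\partial_v\otimes\zeta_2$, then $\mathcal C$ contains $\cJ\otimes\zeta_1$ and $\cJ\otimes\zeta_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A dense convex cone is the whole space. So every rational vector is a nonnegative real, hence rational, combination of elements of $E$. If $e$ and $-ne$ lie in $E$, so does $-e$.

(2) The largest subspace contained in $\mathcal C$ is invariant. Pull the given element back by $\pm4^{-j}\id$, multiply by $4^{-j}$, and let $j\to\infty$. This puts the constant term in that subspace. Our linear maps generate the full matrix algebra, so the subspace contains every constant field tensored with $\zeta_i$. The pullbacks by $V,G,\Phi$ and their rotations are unipotent on $\cJ$, so their logarithms preserve the subspace. By Lemma~\ref{L:lie}, so does bracketing with any field vanishing to second order. The brackets of these fields with $\partial_u$ give all remaining jets.
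\end{proof}

Consider two consecutive sites, $0$ and $1$. A {\bf path} is a finite sequence of commands and moves that stays at these sites, and uses M\"obius moves only when the image of the origin has $u=0$. For the next lemma, moves are exact, and each of the six possible pairs (site, command) has an arbitrary polynomial error of degree less than $r$. Let $\kappa_i$ be the constant $\partial_u$ coefficient of the error of $\mathsf s$ at site $i$.

\begin{lemma}[Protected paths]\label{L:protect}
Use the coordinates $(u,v+\kappa_i)$ at site $i$. There are a path from $0$ to $1$ with nominal map $\id$, and paths staying at $0$ with nominal maps $J$ and $\bar J$, whose errors vanish to order $r$ at the origin for every choice of the errors of the commands. We may arrange that $|qu|\le\frac12$ at each M\"obius move for all initial points with $|z|\le10$.
\end{lemma}

\begin{proof}
Let $\cN$ be the rational space of choices of errors. A {\it relation} is a closed path of commands and affine moves with nominal map $\id$. Its error is a polynomial field depending linearly on $\nu\in\cN$. Let $\cN_0$ be the subspace on which all these fields vanish, and let $\mathcal V\subset\cN^*$ be its annihilator.

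Let $\cR$ consist of the paths obtained from the empty path at site $0$ by repeatedly inserting a relation, or a move followed by its inverse. The jets of their errors form a set $E\subset\cJ\otimes\mathcal V$ closed under addition. Write $\bar\gamma$ for the path that retraces $\gamma$. If $\rho$ is closed and nominally trivial, then
\begin{equation}\label{E:conj}
e(\gamma\rho^n\bar\gamma)=e(\gamma\bar\gamma)+n\,\gamma^*e(\rho).
\end{equation}
Divide by $n$ and let $n\to\infty$. We find that $\mathcal C$ is invariant under all closed paths fixing the origin, and these realize $J,D,V,G,\Phi$ and their inverses. We also find that $\mathcal C$ contains the jet of the error of each relation at each rational point. The components of the constant terms of these jets span $\mathcal V$. By Lemma~\ref{L:cone}, $E$ is a group containing a multiple of every vector.

By \eqref{E:conj}, the group $E$ is itself invariant. Using the homotheties $q^2\id$, we see that it contains all constant fields tensored with $\mathcal V$. Its largest rational subspace is invariant, so the proof of Lemma~\ref{L:cone}(2) gives $E=\cJ\otimes\mathcal V$.

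Now let $\nu\in\cN_0$, so that all relations hold to first order. Each command conjugates translations to translations, so its error is constant. The relation $D\circ\mathsf s\circ D^{-1}=\mathsf s^4$ shows that the error of $\mathsf s$ has no vertical part. Thus $\mathsf s$ acts at site $i$ as $(u+v+\kappa_i,v)$. Since $\mathsf n$ commutes with $V$ and with $\mathsf s$, its error is $(\kappa_0-\kappa_1)\partial_v$. The barred commands are exact inverses. Hence in the new coordinates all commands and moves are exact.

For general $\nu$, therefore, the jet of the error of any path in the new coordinates belongs to $\cJ\otimes\mathcal V=E$. Prefixing a suitable element of $\cR$ cancels it. Apply this to $\mathsf n$. Apply the same argument with a single site to $J$ and $\bar J$, written as products of shears. Conjugating the resulting paths by a large homothety gives the last assertion.
\end{proof}

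We can now finish wiring the machine. In the three protected paths, replace each command $\mathsf c$ by $\mathsf c\bar{\mathsf c}\mathsf c\bar{\mathsf c}\mathsf c$. Give all occurrences of commands distinct labels, so that in each quintuple the labels of $\mathsf c$ sum to zero, and so do those of $\bar{\mathsf c}$. By Lemma~\ref{L:phases}(1), the polynomial counter error of a quintuple depends only on the site and on $\mathsf c$. So Lemma~\ref{L:protect} applies to the quintuples.

At a site of color $\ell$, the machine performs $\ell$ and then takes the protected path to the next site. The letters $J,\bar J$ are performed by their protected paths. For each color, install one gate for each pair of consecutive commands in this routine. The labels keep their domains and images disjoint. Finally, at the place where the color $I$ is performed, insert a translation $x\mapsto x+t$. We take $|t|\le\tau$ and count this translation as an error.

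\begin{lemma}[Systematic errors]\label{L:system}
Up to conjugation by a polynomial map $\id+O(A^{104}\eta)$, one cycle through the sites executes $\omega$ with an error $E_\ell+R$ for each letter $\ell$, provided all inputs and outputs of letters are $O(\e)$. Here $|R|_\e=O(A^{-47}\eta)$, and $E_\ell$ is a polynomial field of degree less than $r$ that is the same for all occurrences of $\ell$. Its coefficients are $O(A^{104}\eta)$, apart from a term $5At\,\partial_u$ in $E_I$.
\end{lemma}

\begin{proof}
Use the coordinate $v+\kappa$ at each site. The counter errors cancel by Lemma~\ref{L:protect}, up to $O(A^{103}\e^r\eta)$ and the remainders. Charge each gate error to the site where it occurs. The path between two sites is nominally the identity, so these errors act at the input or the output of the letter at that site. By Lemma~\ref{L:phases}(2), the total for a site is $e+pe'$, with $e,e'$ depending only on its color. In $\ell\bar\ell\ell\bar\ell\ell$, the three copies of $\ell$ are pulled back by the same map, and so are the two copies of $\bar\ell$. Thus \eqref{E:sums} removes the dependence on the site. The shift $\kappa$ and the charges that straddle the start of the cycle amount to a conjugation.
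\end{proof}

The {\bf data coordinate} is $z/\sigma$. The letters $\ell$ and $\bar\ell$ have unrelated errors, but a longer word does invert $\ell$.

\begin{lemma}[True inverses]\label{L:inverse}
For each $\ell\in\{I,J,T,G,\Phi\}$ there is a word $\ell^{-1}$, independent of $N$, such that $\ell\ell^{-1}$ has nominal map $\id$ and error $O(A^{-20}\eta)$ in the $C^r$ norm on bounded sets of the data coordinate.
\end{lemma}

\begin{proof}
Put $K=200a$, so that $\e^K=A^{-20}$. For every letter $\ell\ne\bar h$, write the error of $\ell\bar\ell$, truncated below degree $r$, as $\e\nu_\ell(z/\e)$. Regard $\nu=(\nu_\ell)$ as a variable in a fixed space $\cN$. Its actual value is $O(A^{112}\eta)$.

Let $\mathcal G$ be the set of words in $J,D,V,W,G,\Phi$ and their bars. Start with the words $\gamma(\ell\bar\ell)^n\bar\gamma$, where $\ell\neq\bar h$, and $\gamma$ is either empty or $(hJh\bar J)^{K+1}$ followed by a word in $U,\bar U,J,\bar J$. Close this set under concatenation and under $\rho\mapsto\gamma\rho\bar\gamma$ for $\gamma\in\mathcal G$. Call the result $\cR$.

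Pair each letter of a word in $\cR$ with its bar. The error is then a sum of pullbacks of fields $\e\nu_\ell(z/\e)$ by maps $z\mapsto\e n+Sg(z)$. Here $n\in\mathbb Z^2$, $g\in\mathcal G$, and up to rotations $S=\operatorname{diag}(\e^i,\e^j)$ with $0\le i,j\le K+1$ and $|i-j|\le1$. Such a pullback equals
\[
Dg^{-1}\,\e S^{-1}\,\nu_\ell\big(n+\e^{-1}Sg(z)\big).
\]
At least one of $\e S^{-1}$ and $\e^{-1}S$ is polynomial in $\e$. So the terms of degree less than $K$ have coefficients in $\e^{-K}\Q[\e]$, and the rest is $O(\e^{-K}\sigma^K|\nu|)=O(\e^{9K}|\nu|)$ for $z=O(\sigma)$.

Keep jets of degree less than $K$, modulo $\e^{9K}$. The errors of $\cR$ then form a set $E\subset\cJ\otimes\mathcal V$ closed under addition, where
\[
\mathcal V=\cN^*\otimes\big(\e^{-K}\Q[\e]/\e^{9K}\Q[\e]\big).
\]
By \eqref{E:conj}, the cone $\mathcal C$ is $\mathcal G$-invariant and contains elements with constant term $\e^{-K}\nu_\ell(n)$, for all $\ell$ and $n$. Evaluations at integer points span $\cN^*$, so Lemma~\ref{L:cone}(2) gives $\cJ\otimes\e^{-K}\cN^*\subset\mathcal C$. Since $W^*\partial_u-\partial_u=-\e\partial_v$, the same lemma gives all higher powers of $\e$ in turn. Thus $E$ is a group.

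Choose $\rho\in\cR$ whose truncated error is minus that of $\ell\bar\ell$, and put $\ell^{-1}=\bar\ell\rho$. In the data coordinate, the discarded terms are $O(\e^{9K}|\nu|/\sigma)$. The remainders of Lemma~\ref{L:system} contribute $O(\e^{-K-1}A^{-47}\eta/\sigma)$. Both are $O(A^{-20}\eta)$.
\end{proof}

\section{Programming the machine}\label{S:program}

In this section $(u,v)$ denotes the data coordinate. The letters $I,T,\Phi,G$ are nominally the time $\sigma$ maps of
\[
X_0=0,\quad X_1=\partial_u,\quad X_2=u^2\partial_u,\quad X_3=u^2\partial_v.
\]
The words $J\ell J^{-1}$ give the rotated fields $X_4,X_5,X_6$.

To first order, $\exp(\sigma(X+\nu))$ has error $\sigma\sum_j(\sigma\ad X)^j\nu/(j+1)!$. Invert this series and truncate it. By Lemmas~\ref{L:system} and~\ref{L:inverse}, we obtain polynomial fields $\nu_i$ of degree less than $2r$, with coefficients $O(A^{112}\eta)$, such that
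\begin{equation}\label{E:model}
\text{fixed words execute }\exp(\pm\sigma(X_i+\nu_i))\text{ up to errors }O(A^{-20}\eta).
\end{equation}
Let $t'$ be the constant $\partial_u$ coefficient of $\nu_0$. Lemma~\ref{L:system} gives
\begin{equation}\label{E:t}
|t'-Lt|\le\tau,\qquad L=5AN^2.
\end{equation}
Put $\delta=(A^{112}\eta)^2$. We now show that suitable words are sensitive to no part of $\nu=(\nu_i)$ other than $t'$.

\begin{lemma}[Rigidity]\label{L:rigid}
There is a polynomial field $Y$, linear in $\nu$, such that the fields $\tilde X_i=(\id+Y)^*(X_i+\nu_i)$ have the following property. For all $X,X'\in\g$, some rational Lie polynomial in the $\tilde X_i$, independent of $\nu$, equals $X+t'X'+O(\delta)$.
\end{lemma}

\begin{proof}
Let $\cN$ be the rational space of tuples $\nu$. Modulo terms quadratic in $\nu$, the fields $X_i+\nu_i$ generate a subalgebra $\mathfrak h$ of $\g\oplus(\g\otimes\cN^*)$, which projects onto $\g$. The kernel of this projection is a $\g$-submodule. By Lemma~\ref{L:lie} it is $\g\otimes\mathcal V$ for a subspace $\mathcal V\subset\cN^*$. It contains $X_0+\nu_0=\nu_0$, so $t'\in\mathcal V$.

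For $\nu$ annihilated by $\mathcal V$, the algebra $\mathfrak h$ is the graph of a derivation of $\g$, which we can write as $-\ad Y(\nu)$. Extend $Y$ linearly to $\cN$. Then $\mathfrak h$ contains $X-[Y,X]+t'X'$ for all $X,X'$. Pulling back by $\id+Y$ removes the bracket.
\end{proof}

\begin{definition}[Programmable maps]
Let $g$ be a map, depending on $N$ and $t'$, defined near a compact set. A {\bf $(j,\gamma)$-word} for $g$ is a word in the maps $\exp(\pm\sigma\tilde X_i)$, depending on $N$ but not on $\nu$, such that for large $N$:
\begin{enumerate}
\item it has length at most $N^{1+\gamma}$ and can be printed using $(1+\gamma)\log_2N$ bits of memory;
\item its composition is within $N^\gamma\delta$ of $g$ in the $C^j$ norm near the set;
\item there its initial segments have uniformly bounded images, and they and their inverses have $C^j$ norm at most $N^\gamma$.
\end{enumerate}
We call $g$ {\bf programmable} if such words exist for all $j$ and all $\gamma>0$.
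\end{definition}

We will concatenate boundedly many words, and repeat a word at most $N^c$ times. Suppose the exact partial compositions stay bounded, and that they and their inverses have derivatives $N^{O(c)}$. Then a telescoping sum shows that these operations turn $(j+1,\gamma)$-words into $(j,O(\gamma+c))$-words. Since $\gamma$ and $c$ can be taken arbitrarily small, we leave this bookkeeping implicit.

\begin{lemma}[Cut-off flows]\label{L:flows}
Let $\chi$ be the indicator function of the inside or outside of a rational ellipse, and let $X\in\g$ or $X\in t'\g$. Let $s=q2^{-i}$, with $q$ a fixed rational and $0\le i=O(\log N)$. Then $\exp(s\chi X)$ is programmable, uniformly in $i$, on any compact set whose trajectories stay bounded and away from the ellipse.
\end{lemma}

\begin{proof}
We use Mal'cev's theorem~\cite{Ma} that every element of the rational completion of a free nilpotent group has a positive power in the group. Thus for each homogeneous rational Lie polynomial $Z(x_1,x_2,\dots)$ and each order of accuracy, some group word in the $e^{x_i}$ equals $e^{nZ}$ to that order, for some integer $n\ge1$.

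{\it Short times.} Call a field $X$ {\it available} if, for all $j,\gamma$ and rational $0<c\le1$, there is an integer $n\ge1$ such that $\exp(n\theta X)$ has a $(j,\gamma)$-word, where $\theta=N^{-c}$. Each $\tilde X_i$ is available, by repetition. Since $\delta$ is a fixed power of $\theta$, Mal'cev's theorem shows that the available fields form a rational Lie algebra; for brackets use steps of order $\sqrt\theta$. Changes of size $O(\delta)$ are harmless. By Lemma~\ref{L:rigid}, all of $\g+t'\g$ is available on every compact set.

{\it Cut-offs.} Write the ellipse as $\varrho=1$, where $\varrho$ is a positive quadratic form in the displacement $w$ from its center. It suffices to treat the inside. Let $\phi^S$ be the flow of
\[
Z=(\varrho-1)(2-\varrho)\,w.
\]
On compact sets off the ellipse, $\varrho\circ\phi^S$ tends to $0$ inside and to $2$ outside, exponentially fast with all derivatives. Let $\pi$ be a rational polynomial that agrees with $1$ at $0$, and with $0$ at $2$, to order $d$. Since $\phi^S$ preserves $Z$,
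\[
(\phi^S)^*(\pi(\varrho)Z)=\pi(\varrho\circ\phi^S)\,Z.
\]
Take $S=\gamma'\log_2N+o(1)$, a whole number of short steps of $Z$. The flow stays bounded and has derivatives $N^{O(\gamma')}$, independently of $d$. Choose $\gamma'$ small, and then $d$ so large that the right side is $\chi Z+O(\delta)$. Conjugating the word for $\exp(n\theta\pi(\varrho)Z)$ by the word for $\phi^S$ shows that $\chi Z$ is available. Off the ellipse $\chi$ is locally constant, and $\g$ is simple. So brackets give all of $\chi\g$ and $t'\chi\g$.

{\it Exact times.} Suppose first that $X$ is an eigenvector, with nonzero eigenvalue, of $\ad X'$ for some $X'\in\g$. Then $\chi X$ is a homogeneous Lie polynomial of any prescribed degree $d$ in $X'$ and $\chi X$. Hence we have words for $\exp(n\theta^d\chi X)$, with a common $n$, for all $d$ up to any fixed bound. Long division gives
\[
s/n=\sum_dn_d\theta^d+O(\delta),
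\]
with boundedly many integers $n_d=O(1/\theta)$, computable with $O(c\log N)$ bits. Repeat the $d$th word $n_d$ times, taking $c$ small.

Monomial fields of degree other than one, about any rational center, are eigenvectors of this kind, and they span $\g$. So a general $X$ is a sum of fields for which all our times are possible. Mal'cev's theorem for this sum, with steps $s\theta/n$, gives $\exp(s\theta\chi X)$. Repeat it $1/\theta$ times.
\end{proof}

\section{Renormalization}\label{S:renorm}

We now place the machine in the disc $\DD$ of radius $10$ about the origin of the $(u,v)$ plane. The result is an embedding $H_t$ of a compact set $\cD$, defined for $|t|\le2L\tau$. It has four parts.

{\it The machine.} Scale the occupied parts of all rooms by one small rational square, and translate them to disjoint positions in the disc $\mathcal E$ of radius $\frac1{10}$ about $(-\frac12,0)$. Leave most of $\mathcal E$ empty.

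{\it The valve.} Let
\[
\Pi=[-3,0]\times[-1,1],\qquad \Gamma=[-\tfrac18,\tfrac23]\times[-\tfrac14,\tfrac14].
\]
On the closed $\frac1{100}$-neighborhood $\mathcal A$ of $\partial\Pi\cup\Gamma$, put
\[
H_t(u,v)=\Big(\frac u{1-u}+\frac\tau2+t,\ \exp(-1)\,v\Big).
\]

{\it The exit.} For the branch $(x/(1-x),y)$ that performs the color $\Phi$, take as domain a thin ellipse around $[-1.1,0.7]\times\{0\}$. For $\bar\Phi$, take one around the image of this segment. In the source room of the $\Phi$ branch, add a branch on a thin ellipse around $[1,2]\times\{0\}$. It is a homothety taking that segment onto $[-0.12,-0.08]\times\{0.2\}\subset\Gamma$.

{\it The entrance.} Send a small disc about $(-1,0)$ to a disc about the origin of a new room. Contract it by the factor $A^{-103}$, using the stretcher $(4,\frac1{16})$ and its exchange. Then translate the origin to the point $(-1,Bp_{0,5})$ in the target room of the $\Phi$ branch. Let $\Delta$ be the closed disc of radius $A^{-104}$ about $(-1,0)$.

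The domains are pairwise disjoint, and so are the images. Moreover $\cD\subset\{u<0.7\}$ and $H_t(\cD)\subset\{u>-0.8\}$.

\begin{lemma}\label{L:self}
The map $H_{t'}$ is programmable on $\cD$, by an algorithm that is given the binary digits of $p_{0,5}$. The maps $H_t$ extend, smoothly in $t$, to diffeomorphisms supported in $\DD$ and isotopic to the identity.
\end{lemma}

\begin{proof}
We write $H_{t'}$ as a composition of flows from Lemma~\ref{L:flows}. Shrink each component of $\cD\setminus\mathcal A$ by a cut-off homothety. Carry it by cut-off translations into $\mathcal E$, along a polygonal path avoiding the other components.

For an affine branch, apply its linear part to the shrunken piece. Shears are flows. On a small piece, $(q^2x,y)$ is a composition of translations and two M\"obius flows: the first supplies the derivative $q^2$, and the second removes the second derivative. For a nonlinear branch, undo the shrinking in an empty part of $\mathcal E$, apply the branch as a flow, and shrink again.

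Next apply the flows of $u^2\partial_u$, $-v\partial_v$, $\frac\tau2\partial_u$ and $t'\partial_u$ for time one, cut off to the outside of $\mathcal E$. The trajectories of $\mathcal A$ avoid $\mathcal E$. Carry the pieces to their destinations, which lie in the same component of the complement of $H_{t'}(\mathcal A)$ as $\mathcal E$, and undo the shrinking. Last, perform the small translations that depend on $N$ or $t'$. The translation by $Bp_{0,5}$ is done one binary digit at a time.

Replacing the indicator functions by smooth cut-offs gives the extension.
\end{proof}

Let $\omega_H$ be an $(r+2,\gamma)$-word for $H_{t'}$, with $\gamma$ small, spelled in letters by \eqref{E:model}. Our program prints
\[
\omega=\Phi^N(\Phi^{-1})^N\,\omega_H\,(\Phi^{-1})^N\Phi^N.
\]
This is not circular. The digits of $p_{0,5}$ are read off from $m$ and the code, and the program receives both as input. In the data coordinate, $\Phi^N$ is nominally $(u/(1-u),v)$. So the outer factors keep $\cD$ and $H_{t'}(\cD)$ bounded, and they cancel in the model \eqref{E:model}.

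Start the cycle at the first command of the path leading to the first site of $\omega$. Let $\iota$ be the affine map, given by \eqref{E:port}, from the data coordinate to the corresponding port. Let $P$ be the number of branches applied in one cycle. A {\bf chart} is a map $\psi=\iota\circ\varphi$ on $\DD$, with $\varphi$ smooth and within $A^{-105}$ of the identity in the $C^1$ norm. Charts are contractions of $\DD$ into itself, with ratio less than $\frac12$. A {\bf long arc} is an arc in $[\frac34,2]\times[-\frac14,\frac14]$ joining the vertical sides. Put
\[
\mathcal U=\{(t,F):\ |t|\le2L\tau,\ \|F-H_t\|_{C^r(\cD)}<\eta\}.
\]

\begin{theorem}[Renormalization with one unstable direction]\label{T:renorm}
For large $k$, and then large $m$, every $(t,F)\in\mathcal U$ has these properties.
\begin{enumerate}
\item[\bf R1] If $|t|\le\tau$, there are a chart $\psi$ and a pair $(t',F')\in\mathcal U$, continuous in $(t,F)$, with $F^P\circ\psi=\psi\circ F'$ on $\cD$ and $|t'-Lt|\le\tau$. The sets $F^i\psi(\cD)$, $0\le i<P$, are pairwise disjoint. Each lies in the interior of a convex component of $\cD$ that misses $\Delta$.
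\item[\bf R2] If $t<-\tau$, then $F(\partial\Pi)\subset\inter\Pi$.
\item[\bf R3] If $|t|\le\tau$ and $\psi$ is any chart, an iterate of $F$ maps $\Delta$ into $\psi(\Delta)$.
\item[\bf R4] If $|t|\le\tau/8$, the image of a long arc under any chart has a subarc that an iterate of $F$ maps onto a long arc.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf R1.} Let $\varphi$ combine the conjugations of Lemmas~\ref{L:system} and~\ref{L:rigid}. It and $t'$ depend continuously on $t$ and on finitely many jets of $F$. The word has at most $N^2$ letters. For small $\gamma$, its initial segments amplify the errors in \eqref{E:model} by at most $N$. Applying Lemma~\ref{L:add} to the machine and to the model gives
\[
\|\psi^{-1}F^P\psi-H_{t'}\|_{C^r(\cD)}=O(N^3A^{-20}\eta)+O(N^C\eta^2)+O(N\delta).
\]
For large $k$ this is less than $\eta$. All orbits stay within $N^C\eta$ of the nominal ones, so they do follow the intended branches. The bound on $t'$ is \eqref{E:t}.

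If two of the sets $F^i\psi(\cD)$ met, some point of $\psi(\cD)$ would reach $\psi(\DD)$ at a time strictly between $0$ and $P$. But at such times it visits that port only with another label or another address, and addresses differ by at least $A^{-1/2}$.

{\bf R2.} The right side of $\Pi$ is mapped into $\{u\le\tau/2+t+\eta\}\subset\{u<0\}$. The other inequalities follow from the formula for the valve.

{\bf R3.} Nominally, the entrance puts the center of $\Delta$ at $z=(-1,0)$, just as letter number $0$ is completed. The remaining $N-1$ letters $\Phi$ take it to $z=(-\sigma,0)$, whose data coordinate is $(-1,0)$. The image of $\Delta$ has data radius $O(A^{-104}A^{-103}A/(\sigma B))=O(A^{-105})$. The passage has length and derivatives at most $N^C$, so the perturbation moves this image by at most $N^{C'}\eta$. Hence it lies in $\psi(\Delta)$.

{\bf R4.} The first $N-1$ letters of $\omega$ take the data coordinate $u$ to the point $z$ with first component
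\[
\frac{\sigma u}{1-u+\sigma u}.
\]
Choose a subarc on which this runs through $[0.9,2.1]$. At the inputs of the earlier letters it is below $0.68$, so the subarc follows the machine, again up to $N^C\eta$. On reaching the source room of the next $\Phi$ branch, it crosses the domain of the exit. A subarc is therefore mapped to an arc in $\Gamma$ whose endpoints $z_-$ and $z_+$ are within $o(1)$ of $(-0.12,0.2)$ and $(-0.08,0.2)$.

On $\Gamma$, the map $F$ increases $u$ by at least $\tau/4$ and keeps $|v|\le\frac14$. Its derivative preserves the cone $|dv|\le30\,du$, and $z_+-F^3z_-$ lies in this cone. Since $\Gamma$ is convex, $F^{n+3}z_-$ stays to the left of $F^nz_+$ for as long as the orbit of $z_+$ stays in $\Gamma$.

Let $n$ be the first time at which $u(F^nz_-)>\frac14$. Then $u(F^nz_-)<0.34$, and three more iterates would give $u>1$. So the orbit of $z_+$ leaves $\Gamma$ by time $n$. Going along the arc from $z_-$, there is thus a first point whose $n$th iterate has $u=\frac23$. The image of this subarc under $F^{n+1}$ runs from $u<\frac34$ to $u>2$, and contains a long arc.
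\end{proof}

\section{Failure of the explosion classification}\label{S:main}

Let $\Sigma=\{1\}\times[-\frac14,\frac14]$. Under the extension of Lemma~\ref{L:self}, the image of $\Sigma$ lies in the unbounded component of the complement of $H_t(\cD)$, and so does $\Delta$. Composing with a diffeomorphism supported in that component, we arrange that $\Sigma$ is mapped into $\inter\Delta$ for all $|t|\le\tau$. Embed $\DD$ in $M$. Then
\[
\mathcal O=\{(f_\lambda):\ (\lambda\tau,f_\lambda|_{\cD})\in\mathcal U\text{ and }f_\lambda(\Sigma)\subset\inter\Delta\text{ for all }\lambda\},
\]
restricted to maps isotopic to the identity, is open and nonempty.

Given $f=f_\lambda$, start from $(t_0,F_0)=(\lambda\tau,f|_{\cD})$ and apply R1 for as long as $|t_n|\le\tau$. We get pairs $(t_n,F_n)$ and charts $\psi_n$. With $\Psi_n=\psi_1\circ\dots\circ\psi_n$, we have $f^{P^n}\Psi_n=\Psi_nF_n$ on $\cD$. Call $\lambda$ {\bf negative} if the process stops with $t_n<-\tau$, {\bf positive} if it stops with $t_n>\tau$, and {\bf critical} if it never stops.

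\begin{lemma}[Trapping]\label{L:trap}
If $\lambda$ is negative, no point of $\Delta$ is chain recurrent.
\end{lemma}

\begin{proof}
Let the process stop at $n\ge1$, and put $\Pi_n=\Psi_n(\Pi)$. For $i<P^n$, the curve $f^i(\partial\Pi_n)$ lies in a convex component of $\cD$ missing $\Delta$. By induction and the Jordan curve theorem, so does the disc $f^i(\Pi_n)$. Then R2 gives $f^{P^n}(\Pi_n)\subset\inter\Pi_n$.

By R3, the orbit of each $x\in\Delta$ enters $\Psi_n(\Delta)\subset\Pi_n$. If $x$ were chain recurrent, its whole orbit would lie in $\bigcup_{i<P^n}f^i(\Pi_n)$. This set misses $\Delta$.
\end{proof}

For critical $\lambda$, put $\Lambda_n=\bigcup_{i<P^n}f^i\Psi_n(\cD)$ and $\Lambda=\bigcap_n\Lambda_n$.

\begin{lemma}[Recurrence]\label{L:rec}
If $\lambda$ is critical, some interior point of $\Delta$ is chain recurrent. The set $\Lambda$ is compact and forward invariant, attracts every point of $\Delta$, and contains no periodic point.
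\end{lemma}

\begin{proof}
Since $|t_{n+1}|\le\tau$, R1 gives $|t_n|\le2\tau/L<\tau/8$ for all $n$. Take any long arc and apply R4 to $F_{n-1},\dots,F_0$ in turn. Every long arc meets $\Sigma$. So some point of $\Psi_n(\DD)$ has a forward iterate $x_n\in f(\Sigma)$. Let $x\in f(\Sigma)\subset\inter\Delta$ be a limit point of the $x_n$.

By R3, the orbit of $x$ visits $\Psi_n(\DD)$, whose diameter tends to zero. Follow this orbit there, jump to the orbit leading to $x_n$, and then jump to $x$. Thus $x$ is chain recurrent.

The sets $\Lambda_n$ are nested, and $f(\Lambda_{n+1})\subset\Lambda_n$. By R3, every orbit from $\Delta$ eventually stays in each $\Lambda_n$. By R1 and induction, the $P^n$ sets forming $\Lambda_n$ are pairwise disjoint. Since $f$ is injective, an orbit that stays in $\Lambda_n$ visits them cyclically. So a periodic point of $\Lambda$ would have period at least $P^n$ for every $n$.
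\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:one}]
The negative parameters form an open set, and so do the positive ones. This follows from the continuity in R1, because $t_n$ near $\pm\tau$ either stops the process or forces $\pm t_{n+1}>\tau$. The parameter $-1$ is negative and $1$ is positive. Hence the least parameter $\lambda_0$ that is not negative is critical. Now apply Lemmas~\ref{L:trap} and~\ref{L:rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:two}]
The parameter $\lambda_0$ is the least one at which $\Delta$ contains a chain recurrent point. It is therefore a lower semicontinuous function on $\mathcal O$, and its points of continuity form a residual set $\mathcal O'$.

Let $(f_\lambda)\in\mathcal O'$, and let $Z$ be a compact set disjoint from $\Lambda$. We claim that if $\phi$ is a diffeomorphism supported in $Z$ and close enough to the identity, then $(f_\lambda\circ\phi)$ lies in $\mathcal O'$ and has the same $\lambda_0$.

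Choose $n$ with $\Lambda_n\cap Z=\emptyset$. Consider a family $(g_\lambda)$ near $(f_\lambda)$, and $\lambda$ in a small interval about $\lambda_0$. The first $n$ renormalizations of $g_\lambda$ exist, and its set $\Lambda_n$ misses $Z$. Renormalize $g_\lambda\circ\phi$ using the charts and the numbers $t_i$ of $g_\lambda$. For $\phi$ near the identity, the first $n$ pairs remain in $\mathcal U$, with the same itineraries. From level $n$ on, the pairs are unchanged. Since R3 and R4 hold for arbitrary charts, the proofs of Lemmas~\ref{L:trap} and~\ref{L:rec} apply to this sequence. To the left of the small interval, $\Delta$ stays free of chain recurrence by upper semicontinuity.

It follows that $(g_\lambda\circ\phi)$ and $(g_\lambda)$ have the same explosion parameter for every $(g_\lambda)$ near $(f_\lambda)$. This proves the claim. Retaining the old charts, the set $\Lambda$ is also unchanged, so the claim can be applied repeatedly.

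Let $\mathcal K_j$ be the open set of diffeomorphisms whose periodic points of period at most $j$ are hyperbolic, with their stable and unstable manifolds of intrinsic radius $j$ transverse. The standard proof of the Kupka--Smale theorem~\cite{PM} reaches $\mathcal K_j$ by two arbitrarily small perturbations. The first is supported near the compact set of points of period at most $j$. The second is supported near the compact pieces of their stable manifolds. Both sets miss $\Lambda$, because $\Lambda$ is closed, forward invariant and free of periodic points.

By the claim, the families with $f_{\lambda_0}\in\mathcal K_j$ are dense in $\mathcal O'$. They are also open in $\mathcal O'$, since $\lambda_0$ is continuous there. Intersecting over $j$ gives a residual subset of $\mathcal O$ on which $f_{\lambda_0}$ is Kupka--Smale.
\end{proof}

\end{document}
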